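\documentclass[11pt]{article}
\usepackage[OT4]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\nav}{\operatorname{nav}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Steered random walks cover every graph in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the $\eps$-steered random walk, each step goes to a uniformly random neighbor, except that with probability $\eps$ a controller picks the neighbor. We prove that for every fixed $\eps>0$ the controller can make the walk traverse all $m$ edges of any connected graph in $O(m)$ expected steps. This is optimal on every graph. In particular, every connected $n$-vertex graph of bounded degree has optimal cover time $\Theta(n)$, both for the steered walk and for the two-choice walk. The best previous bound for these graphs was $n(\log n)^{O(1)}$, and linear bounds were known only for special families such as expanders.

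The proof has parallels with the method of Kelner and M\k{a}dry for shortcutting a random walk. We cut the graph into pieces of small diameter, replace a whole passage through a piece by one move drawn from its exit distribution, and analyze the resulting chain as an electrical network.
\end{abstract}

\section{Introduction}

This paper determines how quickly a random walk can be made to explore a graph by a controller who is only rarely allowed to intervene. Left alone, the walk covers a connected graph with $n$ vertices and $m$ edges in $O(mn)$ expected steps \cite{AKLLR}. It needs $\Theta(n^2)$ steps on a path, and at least $(1-o(1))n\ln n$ steps on every graph \cite{Feige}. Depth-first search needs only $O(m)$ steps, but it requires full control. Azar, Broder, Karlin, Linial and Phillips \cite{ABKLP} introduced a model between these extremes, in which each step is handed to a controller with probability $\eps$. Haslegrave, Sauerwald and Sylvester \cite{HSS} studied its cover time when the controller may use the history of the walk. We call this the \emph{$\eps$-steered walk}. A close relative is the \emph{two-choice walk}, in which the controller picks one of two independent random neighbors \cite{GHSS1,GHSS2}.

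Earlier upper bounds on these cover times are of two kinds. The first kind uses the structure of a particular family of graphs. The two-choice walk covers subcubic graphs, tori and bounded-degree trees in linear time \cite{GHSS1}. For bounded-degree regular expanders, a bound of $O(n\log\log n)$ \cite{GHSS2,HSS} was improved to $O(n)$ by Olesker-Taylor, Sauerwald and Sylvester \cite{OSS}. They also showed that linear time is impossible on these graphs if $\eps\to0$.

The second kind applies to all graphs of bounded degree. Bukh and Dubroff \cite{BD} obtained the bound $n^{1+o(1)}$ by covering the graph with slightly overlapping sets of small radius and exploring these sets in depth-first order. Tung and Ueltzen \cite{TU} then found better covers, which give the best bound known so far.

\begin{theorem}[\cite{BD,TU}]
For fixed $\eps>0$ and $\Delta$, the $\eps$-steered walk can cover any connected $n$-vertex graph of maximum degree $\Delta$ in $n(\log n)^{O(1)}$ expected steps.
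\end{theorem}

This leaves open whether the logarithmic factors are needed, that is, whether a fixed amount of control is as good as full control up to a constant factor. The sets in a cover of bounded overlap must in general have logarithmic radius \cite{TU}, so a better cover alone will not decide the question. Our main result settles it, with no assumption on the degrees.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$ there is a constant $C_\eps$ with the following property. On any connected graph with $m$ edges, and from any starting vertex, the $\eps$-steered walk has a strategy that traverses every edge in at most $C_\eps m$ expected steps.
\end{theorem}

Any walk needs $m$ steps to traverse all edges, so the bound is tight on every graph. For sparse graphs it is also tight for visiting all vertices.

\begin{corollary}\label{cor:main}
For fixed $\eps>0$, the optimal cover time of the $\eps$-steered walk is $\Theta(n)$ on connected graphs of bounded average degree. The optimal cover time of the two-choice walk is $\Theta(n)$ on connected graphs of bounded maximum degree.
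\end{corollary}

Our approach shares the use of a decomposition and of electrical estimates with the algorithm of Kelner and M\k{a}dry \cite{KM} for generating random spanning trees, which shortcuts a random walk across pieces of small diameter. We use several ideas from elsewhere. Steering by slowly decaying edge weights goes back to \cite{ABKLP} and is central to \cite{OSS,BD}. Splicing local covering strategies along a tree is from \cite{BD}. Our clusters are those of Miller, Peng and Xu \cite{MPX}, with the overlap estimate of \cite{MPVX}. The comparison of a nonreversible chain with its symmetrization appears in \cite{DS,GL}. We prove the forms of these tools that we need, and otherwise assume only textbook facts about Markov chains and effective resistance \cite{LP}. We do not optimize $C_\eps$, and we make no claim about the time needed to compute the strategy.

\subsection{Steered walks}

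Let $G=(V,E)$ be a connected simple graph with $m\ge1$ edges. Call a distribution on the neighbors of $x$ \emph{legal} if it gives each of them probability at least $(1-\eps)/\deg(x)$. These are exactly the step distributions that the controller can produce. A \emph{strategy} chooses a legal distribution at each step, using its knowledge of $G$, the history, and private coins.

Theorem \ref{thm:main} implies the first part of Corollary \ref{cor:main} directly. For the second part, consider the two-choice walk at a vertex of degree $d$. Suppose we take a given neighbor $y$ whenever it is offered, and the first offer otherwise. Then every other neighbor has probability $(1-1/d)/d$, which is a $(1/d)$-steered step toward $y$. Mixing such rules with the rule ``take the first offer'' simulates any $(1/\Delta)$-steered strategy, as observed in \cite{GHSS2}.

We write $d(\cdot,\cdot)$ for distance in $G$, $B(S,r)$ for the set of vertices within distance $r$ of a set or vertex $S$, and $\vol S=\sum_{x\in S}\deg(x)$.

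\subsection{An outline of our approach}

Kelner and M\k{a}dry cut the graph into pieces of small diameter and bound the time to cover each piece by an electrical argument. They then replace every later passage through a covered piece by one jump drawn from its exit distribution. A steered walk cannot jump. It can, however, imitate the walk on a weighted graph, provided that the weights decay slowly enough. Giving finished regions small weight is our substitute for skipping them.

How we proceed at a scale $r$ depends on the volume of balls of radius $r$. Where these balls are large, an $r$-net is very sparse. We can then afford to give weight $r^2$ to the shortest paths that lead to the net, and such paths have resistance $O(1/r)$. Summing over scales, the remaining targets are at bounded resistance from a common hub, so a weighted walk finds them quickly. Where the balls are small, a slow decay of the weights is enough to confine the walk to a piece. There we can cover the pieces one after another in depth-first order, as one must on a long path.

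The difficulty is that the two kinds of region can be nested inside each other. A walk that is covering a small piece will sometimes slip out into a much larger region, and bringing it back may cost far more than the piece is worth. We therefore let such an attempt fail. At the next scale up, we shortcut the whole attempt to a single move, whose endpoint is its starting point on success and its exit point on failure. Failures disturb the stationary measure of the weighted walk, and we restore it exactly by steering a small current from the exit points back to the starting points. The shortcut chain is not reversible, but its flows are balanced, and this is enough for the electrical estimates.

Finally, there are about $\log^* m$ scales, so we cannot lose even a constant factor, or an additive $\Omega(m)$, at each of them. We arrange that all losses are summable over the scales.

\subsection{Outline of the paper}

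Section \ref{sec:structure} builds a hierarchy of pieces and bounds their total overlap. Section \ref{sec:strategy} defines the strategy that covers a piece. Section \ref{sec:bound} adds up the costs and proves Theorem \ref{thm:main}.

\section{The structure of the graph}\label{sec:structure}

\subsection{Scales}

Put $\delta=\eps/3$, $k=\lceil 2/\delta\rceil+1$ and $a=3k+5$. Let $r_0=1$, let $r_1$ be a large integer, and for $\ell\ge1$ define
\begin{gather*}
v_\ell=\lceil\exp(r_\ell^{1/8})\rceil,\qquad r_{\ell+1}=\lfloor v_\ell^{1/a}\rfloor,\qquad \beta_\ell=r_\ell^{-1/4},\qquad D_\ell=r_\ell^{1/2},\qquad \rho_\ell=\lfloor r_\ell/10\rfloor,\\
q_\ell=\exp(-r_\ell^{1/2}),\qquad Q_\ell=\sum_{i\ge\ell}v_i^3q_i .
\end{gather*}
At \emph{level} $\ell$, the number $r_\ell$ is a radius, $v_\ell$ is a volume threshold, and $q_\ell$ will bound a failure probability.

Any fixed power of $r_\ell$ is much smaller than $r_{\ell+1}$ and $v_\ell$. Any fixed power of $v_\ell$ is much smaller than $v_{\ell+1}$ and $1/q_\ell$. We take $r_1$ large enough, in terms of $\eps$ alone, that each explicit inequality between these parameters used below holds at all levels. For example,
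\begin{equation}\label{eq:params}
r_{\ell+1}\ge r_\ell^{10a},\qquad \sum_{i=1}^{\ell}2D_i\le r_\ell,\qquad \sum_{i\ge1}\frac{6}{r_i}\le1,\qquad v_\ell^5Q_\ell\le\frac{\delta}{r_\ell}\qquad(\ell\ge1).
\end{equation}
The letter $C$ denotes constants that depend only on $\eps$ and $r_1$, and never on the level. Let $L\ge1$ be the smallest integer with $v_L\ge2m$.

\subsection{Heavy vertices and clusters}

For each level $1\le\ell\le L$ we make two random choices. All of these choices are independent.

First, let $K_\ell=\{u:\vol B(u,r_\ell)>v_\ell\}$, and pick a real $\theta_\ell$ uniformly from $[r_\ell,2r_\ell]$. A vertex is \emph{$\ell$-heavy} if it is within distance $\theta_\ell$ of $K_\ell$, and \emph{$\ell$-light} otherwise. Every vertex is $L$-light. The following is immediate; for (b), take the ball $B(u,\theta_\ell)$ around a nearest $u\in K_\ell$.

\begin{fact}\label{fa:heavy}
\textup{(a)} If $y$ is $\ell$-light, then $\vol B(y,r_\ell)\le v_\ell$.

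\textup{(b)} If $y$ is $\ell$-heavy, then $\vol B(y,3r_\ell)>v_\ell$. Moreover, $y$ lies in a connected set of $\ell$-heavy vertices that has volume greater than $v_\ell$ and is contained in $B(y,4r_\ell)$.

\textup{(c)} A given ball of radius $R$ contains both $\ell$-heavy and $\ell$-light vertices with probability at most $2R/r_\ell$.
\end{fact}

Second, give each vertex $u$ an exponential variable $\xi_u$ of rate $\beta_\ell$, and let $s_u=\min(\xi_u,D_\ell)$. Assign each vertex $y$ to the center $u$ that maximizes $s_u-d(u,y)$, breaking ties by a fixed order on $V$. The nonempty classes of this partition are the \emph{clusters} of level $\ell$. Call $x$ \emph{$\ell$-small} if $\vol B(x,r_\ell/2)\le v_\ell$. This property is not random.

\begin{lemma}[cf.\ \cite{MPX,MPVX}]\label{lem:clusters}
Each cluster of level $\ell$ induces a connected subgraph of diameter at most $2D_\ell$. If $x$ is $\ell$-small and $R\le r_\ell/5$, then the expected number of clusters meeting $B(x,R)$ is at most $e^{2\beta_\ell R}+\beta_\ell$.
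\end{lemma}

\begin{proof}
If $y$ is assigned to $u$, then $d(u,y)\le s_u-s_y\le D_\ell$. By the triangle inequality, every vertex on a shortest path from $u$ to $y$ is also assigned to $u$. This proves the first claim.

The center of any cluster meeting $B(x,R)$ lies in $S=B(x,r_\ell/2)$, and $|S|\le v_\ell$. The event that $\xi_u>D_\ell$ for some $u\in S$ therefore contributes at most $v_\ell^2e^{-\beta_\ell D_\ell}\le\beta_\ell$ to the expectation. Outside this event, the center $u$ of a cluster meeting $B(x,R)$ satisfies
\[
\xi_u-d(u,x)\ge\max_{u'\in S\setminus\{u\}}\bigl(\xi_{u'}-d(u',x)\bigr)-2R .
\]
Given the other variables, this inequality is at most $e^{2\beta_\ell R}$ times as likely as the same inequality with $R=0$. Almost surely, the latter holds for exactly one $u\in S$.
\end{proof}

\begin{definition}
A \emph{piece} of level $\ell$ is a cluster of level $\ell$ that contains an $\ell$-light vertex. Its \emph{zone} is $Z(P)=B(P,\rho_\ell)$.
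\end{definition}

If $y\in P$ is $\ell$-light and $x\in Z(P)$, then $B(x,\rho_\ell)\subseteq B(y,r_\ell)$. Every piece whose zone contains $x$ meets $B(x,\rho_\ell)$. Hence Fact \ref{fa:heavy}(a) gives the following.

\begin{fact}\label{fa:zones}
The zone of a piece of level $\ell$ has volume at most $v_\ell$. Each vertex lies in the zones of at most $v_\ell$ pieces of level $\ell$.
\end{fact}

\subsection{The hierarchy}

For a piece $P$ of level $j$ and for $0\le i<j$, let
\[
U_i(P)=\{y\in P: y\text{ is $\ell$-heavy for all $\ell$ with }i<\ell<j\},\qquad X_i(P)=U_i(P)\setminus U_{i-1}(P),
\]
where $U_{-1}(P)=\emptyset$. Thus $U_{j-1}(P)=P$, and the sets $X_i(P)$ partition $P$. For $i\ge1$, the vertices of $X_i(P)$ are $i$-light. The \emph{children} of $P$ of level $i$, for $1\le i<j$, are the pieces of level $i$ that meet $X_i(P)$. Together with $X_0(P)$, the children cover $P$. They need not be contained in $P$.

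The \emph{hierarchy} is the forest whose roots are the clusters of level $L$ and in which each node has the children just defined. A piece may occur at several nodes. We denote a node by its piece, and \emph{all sums over $P$ range over nodes}.

For $0\le i<j$, define
\begin{align*}
W_i(P)&=B(U_i(P),6r_i),\\
Y_i(P)&=\sum_{x\in Z(P)}\deg(x)\,e^{-\delta\,d(x,W_i(P))},\\
\partial_i(P)&=\vol\{y\in U_i(P):B(y,4r_i)\not\subseteq U_i(P)\}.
\end{align*}
We set $Y_i(P)=\partial_i(P)=0$ if $i\ge j$ or $U_i(P)=\emptyset$. Note that $W_i(P)\subseteq B(P,6r_{j-1})\subseteq Z(P)$, so $\vol W_i(P)\le Y_i(P)$. The zones of the children of level $i$ lie in $W_i(P)$.

The next lemma says that, over the whole hierarchy, the sets $U_i(P)$ have bounded overlap and small boundary.

\begin{lemma}\label{lem:overlap}
For every $i\ge0$, we have $\E\sum_PY_i(P)\le Cm$ and $\E\sum_P\partial_i(P)\le2m\,r_{i+1}^{-1/5}$.
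\end{lemma}

\begin{proof}
Fix $i<L$, a vertex $x$ and $t\ge0$. Let $\Lambda(x,t)$ be the number of nodes $P$ of level greater than $i$ with $x\in Z(P)$ and $d(x,U_i(P))\le t$. For $i<\ell\le L$, put $t_\ell=t+r_{\ell-1}$ and
\begin{align*}
M_\ell={}&\one[B(x,t_\ell)\text{ has an $\ell$-heavy vertex}]\\
&+\one[B(x,t_\ell+2D_\ell)\text{ has an $\ell$-light vertex}]\cdot\one[x\text{ is $\ell$-small}]\cdot\nu_\ell,
\end{align*}
where $\nu_\ell$ is the number of clusters of level $\ell$ that meet $B(x,\min(t_\ell,r_\ell/5))$. Considering whether $x$ itself is heavy or light shows that $M_\ell\ge1$. Let $\Pi=\prod_{\ell>i}M_\ell$.

We claim that $\Lambda(x,t)\le\Pi$. Take a node $P$ that is counted. Let $P_0,\dots,P_s=P$ be the path to it from a root, with levels $L=\ell_0>\dots>\ell_s$, and put $\ell_{s+1}=i$. Choose
\[
y_0\in P_0,\qquad y_b\in P_b\cap X_{\ell_b}(P_{b-1})\quad(1\le b\le s),\qquad y_{s+1}\in U_i(P)\cap B(x,t).
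\]
For $0\le b\le s$, both $y_b$ and $y_{b+1}$ lie in $P_b$. The vertex $y_b$ is $\ell_b$-light, and $y_{b+1}$ is heavy at all levels strictly between $\ell_{b+1}$ and $\ell_b$.

Consider a level $\ell$ with $\ell_{b+1}<\ell\le\ell_b$. Adding up the diameters of $P_{b+1},\dots,P_s$ and using \eqref{eq:params} gives $d(x,y_{b+1})\le t_\ell$. If $\ell<\ell_b$, so that the path skips level $\ell$, then $y_{b+1}$ shows that the first term of $M_\ell$ is $1$. If $\ell=\ell_b$, then $P_b$ meets $B(x,t_\ell)$, and the light vertex $y_b$ lies in $B(x,t_\ell+2D_\ell)$. Since $x\in Z(P)$, we also have $d(x,P_b)\le\rho_\ell+r_{\ell-1}\le r_\ell/5$. Hence $B(x,r_\ell/2)\subseteq B(y_b,r_\ell)$, so $x$ is $\ell$-small, and $P_b$ is counted by the second term of $M_\ell$. A node is determined by what its path does at each level above $i$, and there are at most $M_\ell$ possibilities at level $\ell$. This proves the claim.

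By Fact \ref{fa:heavy}(c), the probabilities of the two random indicators in $M_\ell$ sum to at most $1+(2t_\ell+4D_\ell)/r_\ell\le1+\beta_\ell t_\ell$. They are independent of $\nu_\ell$, so Lemma \ref{lem:clusters} gives
\[
\E M_\ell\le(1+\beta_\ell t_\ell)(e^{2\beta_\ell t_\ell}+\beta_\ell)\le e^{4\beta_\ell t_\ell}.
\]
The levels are independent, and both $\beta_\ell$ and $\beta_\ell r_{\ell-1}$ at least halve from one level to the next. Therefore
\begin{equation}\label{eq:product}
\E\,\Pi\le\exp\bigl(8\beta_{i+1}(t+r_i)\bigr).
\end{equation}
Since $8\beta_{i+1}\le\delta/2$ and $\beta_{i+1}r_i\le1$, we obtain
\[
\E\sum_PY_i(P)\le\sum_x\deg(x)\sum_{s\ge0}e^{-\delta s}\,\E\Lambda(x,s+6r_i)\le Cm .
\]

For the second bound, take $t=4r_i$. Suppose that $x$ is counted by $\partial_i(P)$ for a node $P$ of level $j$. Then some $w\in B(x,t)$ is either outside $P$, or $\ell$-light for some $i<\ell<j$. In the first case $\nu_j\ge2$, and the indicators multiplying it equal $1$ by the argument above, so $M_j\ge2$. In the second case $x$ is $\ell$-heavy, and $w$ shows that $x$ is $\ell$-small, so $M_\ell\ge2$. The number of such nodes $P$ is thus at most $\Pi\cdot\one[\Pi\ge2]\le2(\Pi-1)$. By \eqref{eq:product}, its expectation is at most $2(\exp(40\beta_{i+1}r_i)-1)\le r_{i+1}^{-1/5}$. Multiply by $\deg(x)$ and sum over $x$.
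\end{proof}

\section{Our strategy}\label{sec:strategy}

In this section the hierarchy is fixed.

\begin{definition}\label{def:task}
Let $P$ be a node of level $j$, and let $z\in B(P,1)$ be a vertex, called its \emph{hub}. A \emph{task} for $P$ is a strategy that starts at $z$, stays in $Z(P)$, and stops after a finite expected number of steps, declaring \emph{success} or \emph{failure}. On success, it has traversed every edge incident to $P$ and is back at $z$. It fails with probability at most $q_j$.
\end{definition}

We construct tasks by induction on the level. We begin with two tools: weights that the controller can realize, and an estimate for shortcut chains.

\subsection{Weights and shortcut chains}

For a function $c$ on the edges, let $\avg_xc$ be its average over the edges at $x$. For $S\subseteq E$, define
\[
c^{(0)}=\one_S,\qquad c^{(h+1)}(xy)=e^{-2\delta}\max\bigl(\avg_xc^{(h)},\avg_yc^{(h)}\bigr),\qquad c_S=\sum_{h\ge0}c^{(h)}.
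\]

\begin{fact}\label{fa:weights}
\textup{(a)} We have $c_S\ge1$ on $S$, and $c_S(xy)\ge e^{-2\delta}\avg_xc_S$ for every edge $xy$. In particular, $c_S>0$ everywhere if $S\ne\emptyset$.

\textup{(b)} We have $c^{(h)}\le e^{-2\delta h}$ and $\sum_ec^{(h)}(e)\le2^h|S|$. If $c^{(h)}(e)>0$, then both ends of $e$ are within distance $h$ of an endpoint of an edge of $S$.
\end{fact}

Part (a) follows by summing the recurrence. Part (b) follows by induction, using
\[
\sum_ec^{(h+1)}(e)\le\sum_x\deg(x)\avg_xc^{(h)}=2\sum_ec^{(h)}(e).
\]

Next, let $H$ be a connected graph with conductances $c>0$ and a vertex $z$, and add a state $*$. A \emph{balanced system} is a countable family of \emph{moves} $\mu$, each with a tail, a head and a flow $F(\mu)>0$, such that:
\begin{itemize}
\item at each state $x$, the total flow $F(x)$ of the moves with tail $x$ is finite and equals the total flow of the moves with head $x$;
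\item each orientation of each edge $e$ of $H$ is a move of flow at least $c(e)$;
\item the only moves involving $*$ are $*\to z$ and $z\to*$, each of flow $1$.
\end{itemize}
The associated chain picks a move with tail at its current state, with probability proportional to flow, and goes to the head of that move. A \emph{round} is an excursion of this chain from $*$.

\begin{lemma}\label{lem:round}
The expected number of times that a round uses a move $\mu$ is $F(\mu)$. Suppose that the effective resistance between $p$ and $z$ in $(H,c)$ is at most $1$. If a set of moves with tail $p$ has total flow $\varphi$, then a round uses at least one of them with probability at least $\varphi/(1+2\varphi)$.
\end{lemma}

\begin{proof}
The chain is irreducible, and $F(\cdot)$ is a stationary measure with $F(*)=1$. So a round visits $x$ an expected $F(x)$ times, which gives the first claim.

Let $g(x)$ be the probability of reaching $p$ before $*$ from $x$. Let $\pi$ be the probability that the chain started at $p$ reaches $*$ before it returns to $p$. Write $\mu^-$ and $\mu^+$ for the tail and head of $\mu$. Since $g$ is harmonic off $\{p,*\}$ and the flows are balanced,
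\[
F(p)\,\pi=\sum_\mu F(\mu)\,g(\mu^-)\bigl(g(\mu^-)-g(\mu^+)\bigr)=\frac12\sum_\mu F(\mu)\bigl(g(\mu^-)-g(\mu^+)\bigr)^2 .
\]
The last expression is at least the energy of $g$ in the network $(H,c)$ with a unit edge from $z$ to $*$ added. The resistance from $p$ to $*$ in that network is at most $2$, so Dirichlet's principle gives $F(p)\pi\ge1/2$.

From any state, the expected number of visits to $p$ before reaching $*$ is therefore at most $1/\pi\le2F(p)$, and the expected number of uses of the given moves is at most $2\varphi$. Let $N$ be their number of uses in a round. Restarting the chain after the first use gives $\varphi=\E N\le\Pr[N\ge1]\,(1+2\varphi)$.
\end{proof}

\subsection{Territories and routes}\label{sec:jobs}

A \emph{territory} is a rooted tree of nodes with hubs, in which the hub of each non-root node is a vertex of its predecessor. The hub of the root is the \emph{anchor}. The \emph{branch} of a node is the subtree rooted at that node.

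To \emph{run} a territory from its anchor, we start the task of the root. When the task of a node first visits the hub of a successor, we suspend it and \emph{enter} the successor. This means that we run the successor's branch in the same way, with fresh randomness, and then resume. If any task fails, the whole run fails and stops where it is. A successful branch returns to its hub, so a suspended task is not affected by the interruption. Each node is entered at most once in a run. A successful run completes the tasks of all nodes and ends at the anchor.

Now fix a node $P$ of level $j$ with hub $z$, and abbreviate $U_i=U_i(P)$ and $X_i=X_i(P)$. We organize the children of $P$ into territories, which also determines their hubs.

For $1\le i<j$, call two children of level $i$ \emph{adjacent} if an edge of $G$ joins a vertex of $X_i$ in one to a vertex of $X_i$ in the other. Each child is adjacent to at most $v_i$ others. For each connected component $\mathcal C$ of this relation, fix a spanning tree, and let $X(\mathcal C)$ be the set of vertices of $X_i$ in its pieces. We form \emph{groups} of level $i$ according to the first case that applies.
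\begin{enumerate}
\item \emph{$\mathcal C$ has at least $v_i$ pieces.} Cut its spanning tree into groups of between $v_i$ and $2v_i^2$ pieces. (Repeatedly remove a minimal rooted subtree with at least $v_i$ nodes, and add the final remainder to the last one removed.) Each group starts a territory of \emph{grade} $i$. Its root is any of its pieces, with a vertex of $X_i$ in that piece as hub.
\item \emph{Some edge $yy'$ has $y\in U_{i-1}$ and $y'\in X(\mathcal C)$.} Then $\mathcal C$ is one group, rooted at the piece containing $y'$, with hub $y$. If $y\in X_0$, the group starts a territory of grade $0$. If $y\in X_{i'}$ with $1\le i'<i$, its root becomes a successor of the child of level $i'$ that contains $y$.
\item \emph{$i<j-1$.} Then $\mathcal C$ is one group, which starts a territory of grade $i$ as in case 1.
\item \emph{$i=j-1$.} Then $\mathcal C$ is one group, which starts the \emph{exceptional} territory. Its root is a piece that contains a vertex of $P$ within distance $1$ of $z$, and its anchor is $z$.
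\end{enumerate}
In cases 3 and 4, $X(\mathcal C)$ is a union of components of the subgraph induced by $U_i$. In case 4 this forces $X(\mathcal C)=P$, so the required root exists. Within a group, the hub of a non-root piece is the endpoint, in its predecessor, of an edge that makes the two pieces adjacent.

\begin{lemma}\label{lem:territory}
A territory contains at most $v_\ell^3$ pieces of level $\ell$. Once a piece of level $\ell$ is entered, its branch fails with probability at most $Q_\ell$. The same holds after any branches have been deleted.
\end{lemma}

\begin{proof}
A group of level $\ell$ has at most $2v_\ell^2$ pieces, and at most $v_i$ groups are attached to a piece of level $i$ in case 2. By induction, the number of pieces of level $\ell$ is at most $2v_\ell^2\max(1,\sum_{1\le i<\ell}v_i^4)\le v_\ell^3$. Levels never decrease along a branch, so a union bound gives the second claim.
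\end{proof}

The \emph{jobs} of $P$ are these territories together with the \emph{edge jobs}. There is one edge job for each $y\in X_0$ and each edge at $y$, and it asks us to traverse that edge. It has anchor $y$ and grade $0$. The \emph{height} $h(T)$ of a territory $T$ is the largest level of a piece in it, and edge jobs have height $0$. The node $P$ has at most $2v_j$ jobs. Every non-exceptional job of grade $i$ has its anchor in $U_i$.

We connect these anchors to the hub by paths called \emph{links}. For $1\le i<j$, let $N_i$ be a maximal subset of $U_{i-1}$ whose vertices are at pairwise distance greater than $6r_i$. Put $N_0=\emptyset$. The \emph{sources} of level $i$, for $1\le i\le j$, are the vertices of $N_{i-1}$ and the anchors of the non-exceptional jobs of grade $i-1$. They all lie in $U_{i-1}$. For each source we fix one link of level $i$. If $i<j$, it is a shortest path to $N_i$. If $i=j$, it is a shortest path to $z$ within $P\cup\{z\}$.

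A link of level $i$ has length at most $6r_i$ and lies in $W_{\min(i,j-1)}(P)$. Following links from the anchor of a non-exceptional job leads to $z$, using at most one link of each level. We call these links the \emph{route} of the job. The exceptional territory is anchored at $z$, and its route is empty.

\subsection{The task of a piece}

The task proceeds in rounds. At first all jobs are \emph{active}. At the start of a round, let $A_i$ be the set of edges on the links of level $i$ in the routes of active jobs. We add the edges of the active edge jobs to $A_1$. Let $E_\ell$ be the set of edges that lie inside the zone of some level-$\ell$ piece of an active territory, counting all the pieces that the territory had originally. Put
\begin{equation}\label{eq:weights}
c=\sum_{i=1}^{j}r_i^2\,c_{A_i}+\sum_{\ell=1}^{j-1}\frac{v_\ell Q_\ell}{\delta}\,c_{E_\ell}.
\end{equation}
This is positive on every edge as long as some job is active.

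An active territory $T$ is given the \emph{rate} $f_T=4^{-h(T)}$. To compensate for failed runs, we define a current $I\ge0$ on oriented edges. Suppose that, with probability $\nu$, a run of what remains of $T$ fails at the vertex $y$ during the task of a piece $P'$. We send $f_T\nu$ units of current from $y$ to the anchor of $T$. The current follows a simple path in $Z(P')$ to the hub of $P'$, then a simple path in the zone of the predecessor of $P'$ to the hub of that predecessor, and so on. Let $I$ be the sum of these currents over all $T$, $P'$ and $y$.

By Lemma \ref{lem:territory}, the paths associated with the zone of one piece of level $\ell$ carry at most $Q_\ell$ units in total. Fact \ref{fa:zones} and \eqref{eq:weights} then give
\begin{equation}\label{eq:current}
I(x,y)\le\sum_\ell v_\ell Q_\ell\,\one[xy\in E_\ell]\le\delta\,c(xy).
\end{equation}

The round uses the following moves on the subgraph induced by $Z(P)$.
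\begin{itemize}
\item An \emph{ordinary step} from $x$ to a neighbor $y$ has flow $c(xy)+I(x,y)$.
\item For each active territory $T$, each possible outcome of a run of $T$ is a single move from the anchor to the vertex where the run stops. Its flow is $f_T$ times the probability of that outcome. These are the \emph{shortcut moves}.
\item The moves $*\to z$ and $z\to*$ have flow $1$. They begin and end the round, and take no time.
\end{itemize}
The current carries the flow of each failed run back to its anchor, so this is a balanced system. The process is given in Table \ref{tab:task}.

\begin{table}[ht]
\caption{The task of a node $P$ of level $j$ with hub $z$}\label{tab:task}
\centering
\fbox{\begin{minipage}{6in}
While some job is active:
\begin{enumerate}
\item Form the balanced system for the active jobs and perform one round. At an anchor, choosing a shortcut move of $T$ means running $T$ and continuing from wherever the run stops.
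\item Deactivate each edge job whose edge was traversed in the round.
\item Delete each branch that was entered and completed successfully in the round. Deactivate each territory whose root has been deleted.
\end{enumerate}
Declare success. The whole process is stopped at once, declaring failure, if the walk reaches a vertex at distance $\rho_j$ from $P$.
\end{minipage}}
\end{table}

The failure of a run is not a failure of the task of $P$. It is just one of the moves. For the analysis, we use the \emph{unstopped process}, which ignores the last sentence of Table \ref{tab:task} and continues inside $Z(P)$. In this process, let $\tau_T$ be the number of rounds in which the job $T$ is active, and let $\nav(P)$ be the expected total number of ordinary steps. Let $\cost(P)$ be the expected number of steps of the task itself, including the steps inside runs.

\begin{lemma}\label{lem:task}
Suppose that the children of $P$ have tasks. Then Table \ref{tab:task} defines a task for $P$. Moreover,
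\begin{equation}\label{eq:life}
\Pr[\tau_T>t]\le\bigl(1-4^{-h(T)-1}\bigr)^t
\end{equation}
for every job $T$ and integer $t\ge0$, and
\begin{equation}\label{eq:recurrence}
\cost(P)\le\nav(P)+\sum_{\ell=1}^{j-1}\ \frac{1+2\cdot4^{-\ell}}{1-Q_\ell}\sum_{P'\text{ child of level }\ell}\cost(P').
\end{equation}
\end{lemma}

\begin{proof}
\emph{Legality.} Until the process is stopped, all neighbors of the current vertex $x$ lie in $Z(P)$. The controller chooses the type of the next move with private coins. Runs are legal by assumption. By Fact \ref{fa:weights}(a) and \eqref{eq:current}, an ordinary step goes to a given neighbor with probability at least
\[
\frac{e^{-2\delta}\avg_xc}{(1+\delta)\deg(x)\avg_xc}\ge\frac{1-3\delta}{\deg(x)}=\frac{1-\eps}{\deg(x)} .
\]

\emph{Lifetimes.} A link of level $i$ in the route of an active job has at most $6r_i$ edges, each of conductance at least $r_i^2$. Effective resistance is a metric, so by \eqref{eq:params} the anchor of an active job is at resistance at most $1$ from $z$. Thus Lemma \ref{lem:round} applies at that anchor. For an edge job, the step along its edge has flow at least $1$, so it is taken in a round with probability at least $1/3$. For a territory, the successful runs have flow at least $f_T(1-Q_1)\ge f_T/2$, so one of them occurs with probability at least $f_T/4$. This proves \eqref{eq:life}.

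In particular, the unstopped process terminates, and its expected number of rounds is at most $\sum_T\E\tau_T\le8\cdot4^jv_j$. At termination the walk is at $z$. It has traversed all edges at $X_0$ and has completed the task of every child, so it has traversed all edges incident to $P$.

\emph{Failure.} All runs, and all edges of the sets $A_i$ and $E_\ell$, lie in $B(P,6r_{j-1})$. Also $\rho_j-6r_{j-1}\ge\rho_j/2$. The coefficients in \eqref{eq:weights} sum to at most $3r_j^2$. By Fact \ref{fa:weights}(b), an edge $e$ with an end at distance $\rho_j$ from $P$ therefore has
\[
c(e)\le\frac{3r_j^2\,e^{-\delta\rho_j}}{1-e^{-2\delta}} .
\]
In the unstopped process, every visit to such a vertex is followed by an ordinary step. There are at most $v_j$ such steps, and each has flow at most $2c(e)$. By Lemma \ref{lem:round}, the probability of failure is at most
\[
8\cdot4^jv_j\cdot2v_j\cdot\frac{3r_j^2\,e^{-\delta\rho_j}}{1-e^{-2\delta}}\le q_j .
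\]

\emph{Cost.} Let $P'$ be a child of level $\ell$ in the territory $T$. Condition on the history up to a round at whose start $P'$ has not been deleted. Let $\varphi\le f_T\le4^{-\ell}$ be the total flow of the runs that enter $P'$. Then $P'$ is entered an expected $\varphi$ times in this round. The runs that enter $P'$ and complete its branch have flow between $(1-Q_\ell)\varphi$ and $\varphi$. By Lemma \ref{lem:round}, $P'$ is deleted after this round with probability at least $(1-Q_\ell)\varphi/(1+2\cdot4^{-\ell})$.

Since $P'$ is deleted only once, summing over the rounds shows that it is entered at most $(1+2\cdot4^{-\ell})/(1-Q_\ell)$ times in expectation. Each entry starts a fresh copy of its task, which takes at most $\cost(P')$ expected steps. This gives \eqref{eq:recurrence}. Finally, $\nav(P)$ is finite, because the flows are bounded and the expected number of rounds is finite.
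\end{proof}

A node of level $1$ has no children, so Lemma \ref{lem:task} provides tasks for all nodes by induction. Once the roots of the hierarchy are given hubs, section \ref{sec:jobs} determines the hubs of all other nodes. Levels strictly decrease along the hierarchy, and the product $\prod_{\ell\ge1}(1+2\cdot4^{-\ell})/(1-Q_\ell)$ converges. Unrolling \eqref{eq:recurrence} therefore gives
\begin{equation}\label{eq:unrolled}
\sum_{P\text{ root}}\cost(P)\le C\sum_P\nav(P).
\end{equation}

\section{Obtaining an $O(m)$ bound}\label{sec:bound}

It remains to bound the right side of \eqref{eq:unrolled}. From now on, expectations are taken over both the hierarchy and the unstopped processes of its nodes. The bounds hold for any choice of hubs for the roots.

\subsection{Counting jobs and links}

Let $k'=k(a+1)$.

\begin{lemma}\label{lem:counting}
We have $\E\sum_P\sum_T\tau_T^{k'}\le Cm$, where $T$ ranges over the jobs of $P$. For each $i\ge2$, the expected number of links of level $i$ in the whole hierarchy is at most $Cm\,r_i^{-a}$.
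\end{lemma}

\begin{proof}
We count the groups of level $\ell$ that a node $P$ of level $j$ forms in each case of section \ref{sec:jobs}.

In case 1, each group contains at least $v_\ell$ vertices of $X_\ell$, so there are at most $Y_\ell(P)/v_\ell$ groups.

In case 2, distinct groups use distinct edges leaving $U_{\ell-1}$, so there are at most $\partial_{\ell-1}(P)$ groups.

In case 3, the set $X(\mathcal C)$ is a union of components of $U_\ell$, and its volume is less than $v_\ell^2\le v_{\ell+1}$. Take $y\in X(\mathcal C)$. It is $(\ell+1)$-heavy, so Fact \ref{fa:heavy}(b) puts it in a connected set $S\subseteq B(y,4r_{\ell+1})$ of $(\ell+1)$-heavy vertices with $\vol S>v_{\ell+1}$. If $B(y,4r_{\ell+1})$ were contained in $U_{\ell+1}$, then $S$ would be contained in $U_\ell$, and hence in $X(\mathcal C)$. This is impossible by volume. So $y$ is counted by $\partial_{\ell+1}(P)$, and there are at most $\partial_{\ell+1}(P)$ groups.

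In case 4, there is one group and $U_\ell=P$. If $P\ne V$, then $\partial_\ell(P)\ge1$. If $P=V$, then $j=L$, there is only one such node, and $1\le2m/r_L$ by the minimality of $L$.

By Lemma \ref{lem:overlap}, the expected number of groups of level $\ell$ in the hierarchy is thus at most $Cm\,r_\ell^{-1/5}$. This also bounds the number of territories of height $\ell$. The expected number of edge jobs is at most $\E\sum_PY_0(P)\le Cm$. Given the hierarchy, \eqref{eq:life} shows that a job of height $\ell$ has $\E\tau_T^{k'}\le C4^{\ell k'}$. Since $\sum_\ell4^{\ell k'}r_\ell^{-1/5}$ converges, the first claim follows.

For $i\ge2$, a source of level $i$ is either the anchor of a group of level $i-1$ from case 1 or case 3, or a vertex of $N_{i-1}$. The balls of radius $3r_{i-1}$ around the vertices of $N_{i-1}$ are disjoint and lie in $W_{i-1}(P)$. Each has volume greater than $v_{i-1}$ by Fact \ref{fa:heavy}(b). Hence $P$ has at most $2Y_{i-1}(P)/v_{i-1}+\partial_i(P)$ links of level $i$. The second claim now follows from Lemma \ref{lem:overlap}, because $v_{i-1}\ge r_i^a$ and $r_{i+1}^{1/5}\ge r_i^a$.
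\end{proof}

\subsection{The total weight over all rounds}

The weights $c_S$ spill far beyond $S$. The next lemma shows that their total is nevertheless small when $S$ is sparse and does not stay active for long.

\begin{lemma}\label{lem:sparse}
Let $S_0\supseteq S_1\supseteq\cdots$ be sets of edges with both ends in $W_i(P)$, and let $\tau(e)$ be the number of indices $t$ with $e\in S_t$. For every $\sigma\ge1$,
\[
\sum_{t\ge0}\ \sum_{e\subseteq Z(P)}c_{S_t}(e)\le C\Bigl(\sigma^k\sum_e\tau(e)^k+\frac{Y_i(P)}{\sigma}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $h_t=\lceil\delta^{-1}\ln(\sigma(t+1)^2)\rceil$, and split the series defining $c_{S_t}$ at $h=h_t$. By Fact \ref{fa:weights}(b), the terms with $h<h_t$ have total weight at most
\[
2^{h_t}|S_t|\le2\sigma^k(t+1)^{k-1}|S_t|.
\]
Moreover, $\sum_t(t+1)^{k-1}|S_t|\le\sum_e\tau(e)^k$.

At most $e^{\delta h}Y_i(P)$ edges inside $Z(P)$ have both ends within distance $h$ of $W_i(P)$. So the terms with $h\ge h_t$ put weight at most
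\[
\sum_{h\ge h_t}e^{-2\delta h}e^{\delta h}\,Y_i(P)\le\frac{C\,Y_i(P)}{\sigma(t+1)^2}
\]
on the edges inside $Z(P)$. Sum both bounds over $t$.
\end{proof}

\begin{lemma}\label{lem:nav}
$\E\sum_P\nav(P)\le Cm$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:round} and \eqref{eq:current}, the expected number of ordinary steps in a round is at most $4\sum_{e\subseteq Z(P)}c(e)$. The sets $A_i$ and $E_\ell$ only shrink from round to round. We apply Lemma \ref{lem:sparse} to each term of \eqref{eq:weights}, and then sum over all nodes using Lemmas \ref{lem:overlap} and \ref{lem:counting}. Recall that $A_i$ lies in $W_{\min(i,j-1)}(P)$ and that $E_\ell$ lies in $W_\ell(P)$.

\emph{The set $A_1$.} Each job contributes at most $6r_1+1$ edges, so $\sum_e\tau(e)^k\le(6r_1+1)\sum_T\tau_T^k$. Taking $\sigma=1$ bounds the total contribution by $Cm$.

\emph{The sets $A_i$ for $i\ge2$.} The lifetime $\tau$ of a link is the largest $\tau_T$ among the jobs whose routes use it, or $0$ if there are none. We have $\tau^k\le r_i+r_i^{-a}\tau^{k'}$, and each job uses at most one link of level $i$. Hence
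\[
\sum_e\tau(e)^k\le6r_i\Bigl(r_i\cdot\#\{\text{links of level }i\}+r_i^{-a}\sum_T\tau_T^{k'}\Bigr).
\]
Summed over the nodes, this has expectation at most $Cm\,r_i^{2-a}$. Taking $\sigma=r_i^3$ and recalling that $a=3k+5$, we bound the total contribution by
\[
r_i^2\cdot C\bigl(r_i^{3k}\cdot m\,r_i^{2-a}+m\,r_i^{-3}\bigr)\le Cm/r_i .
\]

\emph{The sets $E_\ell$.} A territory contributes at most $v_\ell^4$ edges, by Lemma \ref{lem:territory} and Fact \ref{fa:zones}. So $\sum_e\tau(e)^k\le v_\ell^4\sum_T\tau_T^k$. Taking $\sigma=1$ and using \eqref{eq:params}, we bound the total contribution by $(v_\ell Q_\ell/\delta)\cdot Cv_\ell^4m\le Cm/r_\ell$.

Since $\sum_\ell1/r_\ell$ converges, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

An \emph{attempt} from a vertex $s$ proceeds as follows. The controller draws a fresh hierarchy. The clusters of level $L$ partition $V$, and all of them are pieces. Take a spanning tree of their adjacency graph, rooted at the cluster containing $s$. Give the root the hub $s$, and give every other cluster a hub in its predecessor that is adjacent to it. This is a territory with anchor $s$, and the attempt runs it once.

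Each cluster is entered at most once. By \eqref{eq:unrolled} and Lemma \ref{lem:nav}, the attempt therefore takes at most $Cm$ expected steps. There are at most $2m\le v_L$ clusters, so it fails with probability at most $v_Lq_L\le1/2$. If it succeeds, it has traversed every edge of $G$.

These bounds hold for every $s$. After a failure, the controller starts a new attempt from the current vertex. The expected number of attempts is at most $2$, so the expected number of steps until all edges have been traversed is at most $2Cm$. As $r_1$ depends only on $\eps$, so does $C$. \qed

\begin{thebibliography}{99}

\bibitem{AKLLR} R.~Aleliunas, R.~M. Karp, R.~J. Lipton, L.~Lov\'asz, and C.~Rackoff. Random walks, universal traversal sequences, and the complexity of maze problems. In \emph{FOCS}, 1979.

\bibitem{ABKLP} Y.~Azar, A.~Z. Broder, A.~R. Karlin, N.~Linial, and S.~Phillips. Biased random walks. \emph{Combinatorica}, 16, 1996.

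\bibitem{BD} B.~Bukh and Q.~Dubroff. Faster random walks via infrequent steering. arXiv:2605.18712, 2026.

\bibitem{DS} P.~G. Doyle and J.~Steiner. Commuting time geometry of ergodic Markov chains. arXiv preprint, 2011.

\bibitem{Feige} U.~Feige. A tight lower bound on the cover time for random walks on graphs. \emph{Random Structures \& Algorithms}, 6, 1995.

\bibitem{GL} A.~Gaudilli\`ere and C.~Landim. A Dirichlet principle for non reversible Markov chains and some recurrence theorems. \emph{Probability Theory and Related Fields}, 158, 2014.

\bibitem{GHSS1} A.~Georgakopoulos, J.~Haslegrave, T.~Sauerwald, and J.~Sylvester. Choice and bias in random walks. In \emph{ITCS}, 2020.

\bibitem{GHSS2} A.~Georgakopoulos, J.~Haslegrave, T.~Sauerwald, and J.~Sylvester. The power of two choices for random walks. \emph{Combinatorics, Probability and Computing}, 31, 2022.

\bibitem{HSS} J.~Haslegrave, T.~Sauerwald, and J.~Sylvester. Time dependent biased random walks. \emph{ACM Transactions on Algorithms}, 18, 2022.

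\bibitem{KM} J.~A. Kelner and A.~M\k{a}dry. Faster generation of random spanning trees. In \emph{FOCS}, 2009.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{MPVX} G.~L. Miller, R.~Peng, A.~Vladu, and S.~C. Xu. Improved parallel algorithms for spanners and hopsets. In \emph{SPAA}, 2015.

\bibitem{MPX} G.~L. Miller, R.~Peng, and S.~C. Xu. Parallel graph decompositions using random shifts. In \emph{SPAA}, 2013.

\bibitem{OSS} S.~Olesker-Taylor, T.~Sauerwald, and J.~Sylvester. Time-biased random walks and robustness of expanders. arXiv preprint, 2024.

\bibitem{TU} N.~Tung and R.~Ueltzen. On efficient graph covers and steered random walks. arXiv:2607.25016, 2026.

\end{thebibliography}

\end{document}
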